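# PERCOLATION FOR THE TWO-SIDED LEVEL SETS OF THE PLANAR FREE FIELD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the discrete Gaussian free field $\varphi$ with zero boundary values in a box of $\mathbb Z^2$ of size $N$, and the set of sites where $|\varphi|\le h$. We prove that this set crosses macroscopic rectangles with probability at least $1-Ce^{-ch^2}$, uniformly in $N$. Such crossings were previously known for $h$ of order $\sqrt{\log\log N}$, by work of Gao, Nolin and Qian. It follows that the model has a phase transition at a finite height, which was an open problem. We also show that for large $h$ the probability of a connection from the center to the boundary decays polynomially, with an exponent equivalent to $\pi/(16h^2)$ as $h\to\infty$.

## 0 Introduction

This article is concerned with the set where the two-dimensional discrete Gaussian free field has absolute value at most $h$. In a box of size $N$ a typical value of the field is of order $\sqrt{\log N}$, so for fixed $h$ the density of this set tends to zero. Our purpose is to show that it nevertheless contains macroscopic paths, once $h$ exceeds a constant independent of $N$.

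Here is a short description of the model; details are in Section 1. For finite $V\subset\mathbb Z^2$, the field $\varphi$ vanishes outside $V$, and its law $\mathbb P_V$ has density proportional to
$$\exp\Big\{-\frac12\sum_{\{x,y\}\text{ edge}}(\varphi_x-\varphi_y)^2\Big\}.\tag{0.1}$$
Given $h>0$, a site $x$ is *low* if $|\varphi_x|\le h$, and *high* otherwise. A path is low, or high, when all its sites are. Writing $B(0,N)$ and $S(0,N)$ for the $\ell^\infty$-ball and sphere, we set
$$\theta_N(h)=\mathbb P_{B(0,N)}[\text{a low path joins }0\text{ to }S(0,N)].\tag{0.2}$$
Let $\underline\xi(h)$ and $\overline\xi(h)$ be the lower and upper limits of $-\log\theta_N(h)/\log N$ as $N\to\infty$, and define
$$h_c=\inf\{h>0:\ \overline\xi(h)<\infty\}\in[0,\infty].\tag{0.3}$$
For small $h$ a path count gives exponential decay of $\theta_N(h)$, so $h_c>0$. The question is whether $h_c$ is finite.

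For one-sided level sets, crossings at a fixed height are known, see Ding and Li [4]. For two-sided sets the best previous result is due to Gao, Nolin and Qian [6], who obtain low crossings when $h=C\sqrt{\log\log N}$. They use the random walk loop soup of intensity $1/2$, whose occupation field is $\varphi^2/2$. They reach a bounded level only for intensities strictly below $1/2$. Aru, Garban and Sepúlveda [1] prove that for fields with two or more components the low cluster of the boundary degenerates at every fixed height, and they record the conjecture that it is macroscopic for the scalar field. The recent numerical study [7] finds evidence for a transition at a finite height, and notes that its existence is open.

We answer this question. We show in Corollary 3.3 that for all $N\ge6$ and $h>0$,
$$c\,e^{-Ch^2}\le\mathbb P_{B(0,2N)}[\text{no low path crosses }B(0,N)\text{ from left to right}]\le C\,e^{-ch^2}.\tag{0.4}$$
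Thus the crossing probability at heights $h_N$ tends to one exactly when $h_N\to\infty$, however slowly. In Theorem 3.4 we show that
$$0<h_c<\infty,\qquad\text{and}\qquad\lim_{h\to\infty}h^2\,\underline\xi(h)=\lim_{h\to\infty}h^2\,\overline\xi(h)=\frac{\pi}{16}.\tag{0.5}$$
The constant agrees with the continuum theory. In the normalization (0.1), the two-valued set of [2] with values $\pm h$ has dimension $2-\pi/(16h^2)$, see [13].

We turn to the method. Reveal the low cluster of a given set together with its high neighbors, call the revealed set $A$, and let $H$ be the conditional mean of $\varphi$. Then $H$ is harmonic off $A$, with boundary values of modulus greater than $h$. If these values had a single sign, $|H|$ would be large in any large region missed by $A$, and this is unlikely. That is the argument of Bricmont, Lebowitz and Maes [3]. Here, however, the sign can change wherever the field jumps by $2h$. Such places have positive density, and the two signs could cancel in $H$.

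To exclude this cancellation we adapt the scheme by which Sidoravicius and Sznitman [14] rule out long planar $*$-paths in random interlacements. It uses rapidly growing scales $L_n$, a quadratic recursion between successive scales, and a sprinkling of the level whose total amount is small. In our setting,
$$q_n\ \text{“=”}\ \text{the probability that a given site is at distance }L_n\text{ from }A\text{ and has }|H|<h_n,\tag{0.6}$$
see (2.5) for the exact definition. The levels $h_n$ decrease but stay close to $h$, and we prove that
$$q_{n+1}\le L_n^8\,q_n^2+L_n^{4-ch^2}.\tag{0.7}$$
The first term accounts for two distant failures at scale $L_n$. A single cluster of failures has small harmonic measure, and is absorbed by lowering $h_n$ to $h_{n+1}$. The remaining possibility is that a nodal line of $H$ crosses many annuli which $A$ also crosses. Each such annulus costs $e^{-ch^2}$, and this gives the second term.

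The square in (0.7) requires a substitute for independence, because $H$ depends on the whole exploration. We dominate events by exponentials of local linear functionals of $\nabla H$, and such bounds multiply over disjoint regions. Expanding a crossing into a binary tree of local events and estimating the leaves together is close in spirit to Ráth's argument [12]. For (0.5) we also use the exploration martingale of Lupu and Werner [11] and Ding and Wirth [5].

Section 1 fixes notation and gathers the standard facts we need. Section 2 contains the renormalization, which is deterministic. In Section 3 we start the induction and deduce (0.4) and (0.5).

The letters $c,C$ stand for positive absolute constants that may vary between occurrences. Numbered constants keep their value. Any dependence on a parameter is displayed, as in $c(\varepsilon)$.

## 1 Notation and some facts about the free field

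We write $|\cdot|$ for the $\ell^\infty$-norm on $\mathbb Z^2$. Distances, diameters, balls $B(x,r)$ and spheres $S(x,r)$ refer to this norm. A *path* makes nearest-neighbor steps, and *connected* refers to such paths. A *$*$-path* makes steps of $\ell^\infty$-length one. A number is *dyadic* if it is a power of $2$. We orient each edge, write $\nabla F$ for the increments of a function $F$ along the edges, and use $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $\ell^2$ scalar product and norm on edges.

We use planar duality in its usual form. A rectangle has a low left-right path if and only if it has no high top-bottom $*$-path. An annulus that is not crossed by a high $*$-path contains a low circuit around its center. We also need the following fact ([8], Lemma 2.23). Let $Z$ be finite and $*$-connected, and let $\widehat Z$ be the complement of the infinite connected component of $\mathbb Z^2\setminus Z$. Then
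$$\{x\notin\widehat Z:\ x\text{ is at distance }1\text{ from }Z\}\ \text{ is connected.}\tag{1.1}$$

Let $P_x$ be the law of simple random walk $X$ started at $x$, and $\tau_V$ its exit time from $V$. The covariance of $\varphi$ is
$$G_V(x,y)=E_x[a(X_{\tau_V}-y)]-a(x-y),\qquad a(x)=\frac1{2\pi}\log(1+|x|)+O(1),\tag{1.2}$$
where $a$ is harmonic off the origin. See Theorem 4.4.4 and Proposition 4.6.2 of [9], whose normalization is four times ours.

By (0.1), $\nabla\varphi$ is a standard Gaussian vector in a subspace of $\ell^2$. Hence for finitely supported $\vartheta$,
$$\mathbb E_V\big[e^{\langle\vartheta,\nabla\varphi\rangle}\big]\le e^{\|\vartheta\|^2/2}.\tag{1.3}$$
Le Jan's isomorphism [10] states that $\varphi^2/2$ is distributed as the occupation field of the loop soup of intensity $1/2$ in $V$. This soup increases with $V$. Therefore
$$\text{if }V\subset V',\text{ then }(|\varphi_x|)_x\text{ under }\mathbb P_V\text{ is stochastically dominated by }(|\varphi_x|)_x\text{ under }\mathbb P_{V'}.\tag{1.4}$$

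We next define the exploration. Let $\Sigma$ be infinite and connected, and let $\Lambda\subset\mathbb Z^2$ satisfy $\Lambda\setminus\Sigma\subset V$. The *set explored from $\Sigma$ in $\Lambda$* is the set $A$ consisting of $\Sigma$ and of the endpoints of all paths in $\Lambda$ that start in $\Sigma$ and whose sites, except possibly the first and last, are low.

Each event $\{A=A_0\}$ depends only on $\varphi|_{A_0}$. By the Markov property, $H=\mathbb E_V[\varphi\mid A,\varphi|_A]$ equals $\varphi$ on $A$, vanishes off $V$, and is harmonic on $V\setminus A$. In particular:
$$\begin{aligned}&\text{i) }A\text{ is infinite and connected;}\\&\text{ii) }H\text{ is harmonic on }\Lambda\setminus A;\\&\text{iii) }|H(z)|>h\text{ whenever }z\in A\cap\Lambda\text{ has a neighbor in }\Lambda\setminus A.\end{aligned}\tag{1.5}$$
A pair $(A,H)$ satisfying (1.5) is called *admissible*. The *depth* $\delta(x)$ of a site is its distance to $A$. It changes by at most one at each step of a $*$-path. For the explored pair, (1.3) and Jensen's inequality give
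$$\mathbb E_V\big[e^{\langle\vartheta,\nabla H\rangle-\|\vartheta\|^2/2}\big]\le1.\tag{1.6}$$

We will use a weak Beurling estimate. There are $c_0\ge1$ and $\alpha\in(0,1]$ such that, if $1\le r\le R$ and an infinite connected set $A$ meets $B(z,r)$, then for every $x$,
$$P_x[X\text{ has visited both }B(z,r)\text{ and }B(z,R)^c\text{ by the time it hits }A]\le c_0(r/R)^\alpha.\tag{1.7}$$
This is classical: in each dyadic annulus that it crosses, the walk closes a loop around $z$ with probability bounded below.

Finally we introduce local averages. For an integer $s\ge1$, let $\mu_s$ be the law under $P_0$ of the first site visited in $S(0,j)$, where $j$ is uniform in $\{s,\dots,2s-1\}$. The hitting distribution of $S(0,j)$ is at most $C/j$ at each site. So $\mu_s$ is supported in $B(0,2s)$ and $\mu_s\le Cs^{-2}$. We put $\bar F(x)=\sum_u\mu_s(u)F(x+u)$.

If $F$ is harmonic on $B(x,4s)$, then $F(x)=\sum_u\mu_s(u)\bar F(x+u)$. Suppose $F$ is also harmonic on $B(y,4s)$, and let $\Psi\ge0$ be convex. Jensen's inequality yields
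$$\Psi(F(x))\le Cs^{-2}\sum_{u\in B(x,2s)}\Psi(\bar F(u)),\tag{1.8}$$
$$\Psi(F(x)-F(y))\le Cs^{-4}\sum_{u\in B(x,2s)}\ \sum_{v\in B(y,2s)}\Psi(\bar F(u)-\bar F(v)).\tag{1.9}$$
If a path $\gamma$ with $|\gamma|$ steps joins $u$ and $v$, then for all functions $F$,
$$\bar F(u)-\bar F(v)=\langle\vartheta_\gamma,\nabla F\rangle,\qquad\|\vartheta_\gamma\|\le C|\gamma|/s,\tag{1.10}$$
where $\vartheta_\gamma$ is supported within distance $2s$ of $\gamma$. Indeed each step of $\gamma$ contributes, up to sign, a translate of $\mu_s$, whose $\ell^2$-norm is at most $C/s$.

## 2 The induction step

This section proves (0.7). We fix $\Lambda\subset\mathbb Z^2$, $h>0$ and $\varepsilon\in(0,\frac12]$. An *event* now means a set of admissible pairs. No constant depends on $\Lambda$.

For finite $U\subset\mathbb Z^2$, the *weight* $w_U(E)$ of an event $E$ is the infimum of $\sum_ib_i$ over all finite families $(b_i,\vartheta_i)$ such that $b_i\ge0$, each $\vartheta_i$ is supported on edges with both ends in $U$, and
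$$1_E(A,H)\le\sum_ib_i\,e^{\langle\vartheta_i,\nabla H\rangle-\|\vartheta_i\|^2/2}\quad\text{for every admissible }(A,H).\tag{2.1}$$

**Lemma 2.1.** *The weight $w_U(E)$ is non-increasing in $U$, and non-decreasing and subadditive in $E$. If $U\cap U'=\emptyset$, then*
$$w_{U\cup U'}(E\cap E')\le w_U(E)\,w_{U'}(E').\tag{2.2}$$
*A pair obtained by exploration in $\Lambda$ belongs to $E$ with probability at most $w_U(E)$.*

*Proof.* The first sentence is immediate. For (2.2), multiply two bounds of the form (2.1), and note that $\|\vartheta+\vartheta'\|^2=\|\vartheta\|^2+\|\vartheta'\|^2$ when the supports are disjoint. The last claim follows from (1.6). $\square$

Fix a dyadic $K$ with $c_0K^{-\alpha}\le\frac12$. Given an integer $k_0\ge100$, define
$$m_n=\lfloor k_n/10\rfloor,\quad k_{n+1}=k_n+4m_n,\quad L_n=2^{k_n},\quad\ell_n=2^{m_n},\quad R_n=L_n\ell_n^2.\tag{2.3}$$
Then $L_{n+1}=L_n\ell_n^4\le L_n^{7/5}$ and $\ell_{n+1}\ge2\ell_n$. We choose $k_0=k_0(\varepsilon)$ so large that $L_0\ge2^{10}K$ and $\sum_n3c_0\ell_n^{-\alpha}\le\varepsilon/4$. The sprinkled levels are
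$$h_0=(1-\tfrac\varepsilon2)h,\qquad h_{n+1}=(1-3c_0\ell_n^{-\alpha})h_n,\qquad\text{so that}\quad h_n\ge(1-\tfrac{3\varepsilon}4)h\ge\tfrac h2.\tag{2.4}$$

Two kinds of sites will matter.

- An *$n$-defect* is a site $x$ with $\delta(x)=L_n$ such that neither $H\ge h_n$ throughout $B(x,1)$, nor $H\le-h_n$ throughout $B(x,1)$.
- An *$n$-zero* is a site $x$ with $\delta(x)\ge L_n$ and $\min_{B(x,1)}H\le0\le\max_{B(x,1)}H$.

An $n$-zero of depth exactly $L_n$ is an $n$-defect. The quantity to be controlled is
$$q_n=\sup\big\{w_{B(x,R_n)}(x\text{ is an }n\text{-defect}):\ B(x,R_n)\subset\Lambda\big\},\tag{2.5}$$
with $\sup\emptyset=0$. We begin by showing that nodal lines can end only at defects.

**Lemma 2.2.** *Let $y\in B(z,R)\subset\Lambda$ be an $n$-zero. Then a $*$-path of $n$-zeros in $B(z,R)$ joins $y$ to an $n$-defect or to $S(z,R)$.*

*Proof.* Let $Z$ be the set of sites reached from $y$ by such $*$-paths. Suppose that $Z$ contains no $n$-defect and misses $S(z,R)$. Then $\delta>L_n$ on $Z$. Every site at distance one from $Z$ therefore lies in $B(z,R)$, has depth at least $L_n$, and is not an $n$-zero. So $H$ has a strict sign on the ball of radius one around each such site. By (1.1), $H$ has a constant strict sign on the set $\Gamma$ appearing there.

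We have $\widehat Z\subset B(z,R)$. Moreover $\widehat Z\cap A=\emptyset$, since $A$ is infinite, connected and disjoint from $Z$. Thus $H$ is harmonic on $\widehat Z$, and all outside neighbors of $\widehat Z$ lie in $\Gamma$. By the maximum principle $H$ has a constant strict sign on $\widehat Z\cup\Gamma$. This set contains $B(y,1)$, a contradiction. $\square$

Where there is no nodal line, the bound at depth $L_n$ extends to larger depths.

**Lemma 2.3.** *Let $\delta(x)>L_n$, and let $O$ be finite with $B(x,1)\subset O\subset\Lambda$. If $O$ contains no $n$-defect and no $n$-zero, there is $\sigma\in\{-1,1\}$ such that*
$$\sigma H(x')\ge h_n\,P_{x'}[X\text{ hits }A\text{ before leaving }O]\quad\text{for all }x'\in B(x,1).$$

*Proof.* Let $O'$ be the connected component of $x$ in $O\cap\{\delta\ge L_n\}$. It contains $B(x,1)$. As it has no $n$-zero, there is a sign $\sigma$ with $\sigma H>0$ on $O'$ and on its neighbors.

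Stop the walk at the first time $\tau$ when it has depth $L_n$ or lies outside $O$. Before $\tau$ it stays in $O'$, where $H$ is harmonic. We always have $\sigma H(X_\tau)>0$. If the walk hits $A$ before leaving $O$, then $X_\tau$ is a site of $O$ of depth $L_n$. This site is not a defect, so $\sigma H(X_\tau)\ge h_n$. Optional stopping gives the claim. $\square$

For dyadic $r$, let $T(z,r)=\{x:\ \frac34r\le|x-z|\le\frac54r\}$. For fixed $z$ these annuli are pairwise disjoint. We define the event
$$\mathcal C_n(z,r)=\{S(z,r)\text{ meets }A\text{ and contains an }n\text{-zero, and }T(z,r)\text{ contains no }n\text{-defect}\}.\tag{2.6}$$
Note that by (1.5) i), $A$ meets $S(z,r)$ whenever $\delta(z)\le r$.

**Lemma 2.4.** *Let $\rho\ge K$ be dyadic.*

*i) Let $y$ be an $n$-zero with $\delta(y)\le2\rho$, and suppose that $B(y,11\rho)\subset\Lambda$ contains no $n$-defect. Then $\mathcal C_n(z',4\rho)\cap\mathcal C_n(z',8\rho)$ occurs for some $z'\in\rho\mathbb Z^2\cap B(y,\rho)$.*

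*ii) Let $\delta(x)=\max(\rho/K,L_n)$, and suppose that $B(x,\rho)\subset\Lambda$ contains no $n$-defect. Then either $|H(x)|\ge h/4$, or $B(x,\rho)$ contains an $n$-zero of depth at most $2\rho$.*

*Proof.* i) Take any $z'\in\rho\mathbb Z^2\cap B(y,\rho)$. Then $\delta(z')\le3\rho$, and both annuli lie in $B(y,11\rho)$. Lemma 2.2, applied in $B(z',8\rho)$, provides $n$-zeros on both spheres.

ii) If $\delta(x)=L_n$, then $|H(x)|\ge h_n$ because $x$ is not a defect. Otherwise $\delta(x)=\rho/K>L_n$, and all sites of $B(x,\rho)$ have depth at most $2\rho$. If none is an $n$-zero, then Lemma 2.3, (1.7) and the choice of $K$ give $|H(x)|\ge h_n/2\ge h/4$. $\square$

We can now estimate the cost of one annulus.

**Proposition 2.5.** *There is $c_1>0$ such that for $h\ge C$, all $n\ge0$, all dyadic $r$, and all $z$ with $T(z,r)\subset\Lambda$,*
$$w_{T(z,r)}(\mathcal C_n(z,r))\le e^{-c_1h^2}.\tag{2.7}$$

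*Proof.* We fix $n$ and use induction on $r$. If $2r<L_n$ the event is empty. So let $r\ge L_n/2$, and put $\rho=r/64$ and $s=\rho/(8K)$. These are integers, since $L_0\ge2^{10}K$.

Let $E_1$ be the part of $\mathcal C_n(z,r)$ on which some $n$-zero of depth at most $2\rho$ lies within distance $\rho$ of $S(z,r)$. Let $E_2$ be the remaining part.

Since $12\rho\le r/4$, Lemma 2.4 i) applies on $E_1$. Thus $\mathcal C_n(z',r/16)\cap\mathcal C_n(z',r/8)$ occurs for one of the boundedly many $z'\in\rho\mathbb Z^2$ within distance $2\rho$ of $S(z,r)$. The two annuli attached to $z'$ are disjoint and lie in $T(z,r)$. By (2.2) and the induction hypothesis,
$$w_{T(z,r)}(E_1)\le Ce^{-2c_1h^2}.\tag{2.8}$$

On $E_2$ there is an $n$-zero $y\in S(z,r)$, and it has $\delta(y)>2\rho$. The sphere is connected and meets $A$, so it contains a site $x$ with $\delta(x)=\max(\rho/K,L_n)$. Lemma 2.4 ii) gives $|H(x)|\ge h/4$. As $y$ is an $n$-zero, some $y'\in B(y,1)$ satisfies
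$$|H(x)-H(y')|\ge h/4.$$
Both $x$ and $y'$ have depth at least $8s$, so (1.9) applies to them.

Let $T'$ be the set of sites within distance $3s$ of $S(z,r)$. For any $\lambda>0$ we obtain
$$1_{E_2}\le Cs^{-4}e^{-\lambda h/4}\sum_{u,v\in T'}e^{\lambda(\bar H(u)-\bar H(v))}.$$
The sum is symmetric in $u,v$, so it covers both signs of $H(x)-H(y')$.

The ratio $r/s$ is an absolute constant, so $s^{-4}|T'|^2\le C$. Any two sites of $T'$ are joined in $T'$ by a path with at most $Cr$ steps. By (1.10), $\bar H(u)-\bar H(v)=\langle\vartheta_{u,v},\nabla H\rangle$, where $\|\vartheta_{u,v}\|\le C$ and $\vartheta_{u,v}$ is supported in $T(z,r)$. Taking $\lambda$ to be a small multiple of $h$, we find
$$w_{T(z,r)}(E_2)\le Ce^{-\lambda h/4+C\lambda^2}\le Ce^{-c_2h^2}.\tag{2.9}$$

Choose $c_1=c_2/2$. The constants $C$ in (2.8) and (2.9) do not depend on $n$ or $r$. Hence the sum of these two bounds is at most $e^{-c_1h^2}$ once $h\ge C$. $\square$

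The next proposition is the induction step.

**Proposition 2.6.** *For $h\ge C$ and all $n\ge0$,*
$$q_{n+1}\le L_n^8\,q_n^2+L_n^{4-c_1h^2/20}.\tag{2.10}$$

*Proof.* Write $L,\ell,m$ for $L_n,\ell_n,m_n$. Let $B(x,R_{n+1})\subset\Lambda$, and put $Q=B(x,2L\ell^6)$. Since $R_{n+1}\ge4L\ell^6$, all boxes and annuli used below lie in $B(x,R_{n+1})$. We claim that if $x$ is an $(n+1)$-defect, one of the following holds:

a) $Q$ contains two $n$-defects at distance greater than $2R_n$;

b) for some $b\in Q$, the event $\mathcal C_n(b,r)$ occurs for all $m-1$ dyadic $r\in[4L\ell^2,L\ell^3]$;

c) the event $\mathcal C_n(x,r)$ occurs for at least $m$ of the $m+1$ dyadic $r\in[L\ell^5,L\ell^6]$.

Suppose that a) fails. If $Q$ contains an $n$-defect, choose one and call it $b$. All $n$-defects in $Q$ then lie in $B(b,2L\ell^2)$, and we set
$$O=B(x,L\ell^5)\setminus B(b,L\ell^3).$$
If $Q$ contains no $n$-defect, we set $O=B(x,L\ell^5)$ and disregard $b$ in what follows. In both cases $O$ contains no $n$-defect.

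We have $\delta(x)=L\ell^4$ and $\delta(b)=L$. Hence $B(x,1)$ lies outside $B(b,L\ell^4/2)$, and in particular inside $O$. Applying (1.7) once around $x$ and once around $b$ gives, for $x'\in B(x,1)$,
$$P_{x'}[X\text{ hits }A\text{ before leaving }O]\ge1-c_0\ell^{-\alpha}-c_0(2/\ell)^\alpha\ge1-3c_0\ell^{-\alpha}.$$
If $O$ contained no $n$-zero, Lemma 2.3 and (2.4) would give $\sigma H\ge h_{n+1}$ on $B(x,1)$. This is impossible, as $x$ is an $(n+1)$-defect. So $O$ contains an $n$-zero. By Lemma 2.2, it is joined by a $*$-path of $n$-zeros in $B(x,L\ell^6)$ either to an $n$-defect or to $S(x,L\ell^6)$.

In the first case the $*$-path runs from outside $B(b,L\ell^3)$ into $B(b,2L\ell^2)$. It meets each sphere $S(b,r)$ in b), and so does $A$. Moreover $|b-x|\le L\ell^6+2L\ell^2$, so the annuli $T(b,r)$ lie in $Q\setminus B(b,2L\ell^2)$ and contain no $n$-defect. Thus b) holds.

In the second case the $*$-path and $A$ both meet each sphere $S(x,r)$ in c). The corresponding annuli lie in $Q$, and the gaps between them are at least $L\ell^5/4$. At most one of them meets $B(b,2L\ell^2)$. Thus c) holds, and the claim is proved.

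The boxes of radius $R_n$ around the two defects in a) are disjoint. Lemma 2.1 and Proposition 2.5 therefore give
$$q_{n+1}\le|Q|^2q_n^2+(|Q|+m+1)\,e^{-c_1(m-1)h^2}.$$
By (2.3) we have $|Q|+m+1\le L^4$ and $m-1\ge k_n/20\ge(\log L)/20$. This yields (2.10). $\square$

**Theorem 2.7.** *Let $h\ge C$ and $20\le\kappa\le c_1h^2/40$. If $q_0\le L_0^{-\kappa}$, then $q_n\le L_n^{-\kappa}$ for all $n\ge0$.*

*Proof.* If $q_n\le L_n^{-\kappa}$, then (2.10) gives $q_{n+1}\le2L_n^{8-2\kappa}\le L_n^{-7\kappa/5}\le L_{n+1}^{-\kappa}$. $\square$

**Remark 2.8.** Lemmas 2.2 and 2.3 rely on the fact that $\mathbb R\setminus[-h,h]$ is disconnected. For a field with several components, the boundary values of $H$ can rotate slowly while keeping a large norm, and no nodal line is forced. This is consistent with the opposite conclusion reached for such fields in [1]. $\square$

## 3 Percolation of the low set for large $h$

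We now start the induction and return to the free field.

**Lemma 3.1.** *There is $c_3(\varepsilon)>0$ such that, for $h\ge C(\varepsilon)$, the number $\kappa=c_3(\varepsilon)h^2$ is at least $20$ and*
$$q_n\le L_n^{-\kappa}\quad\text{for all }n\ge0.\tag{3.1}$$

*Proof.* Let $x$ be a $0$-defect with $B(x,R_0)\subset\Lambda$. Follow a path in $B(x,L_0)$ from $x$ until it first meets $A$, at a site $z$. By (1.5) iii), $|H(z)|>h$. Since $x$ is a defect, some $x'\in B(x,1)$ has $|H(z)-H(x')|\ge\varepsilon h/2$. Hence some edge $e$ of $B(x,L_0)$ has $|\nabla H(e)|\ge t$, where $t=\varepsilon h/(8L_0)$.

For a given edge, the indicator of this event is at most $\sum_\pm e^{\pm t\nabla H(e)-t^2}$. Therefore $q_0\le CL_0^2e^{-t^2/2}$. As $L_0$ depends only on $\varepsilon$, Theorem 2.7 applies when $c_3(\varepsilon)$ is small and $h\ge C(\varepsilon)$. $\square$

Our main estimate is the following.

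**Theorem 3.2.** *For integers $1\le r\le N$, all $V\subset B(0,N)$, $z\in\mathbb Z^2$ and $h>0$,*
$$\mathbb P_V[\text{a high }*\text{-path joins }B(z,r)\text{ to }S(z,3r)]\le C\exp\Big\{-\frac{c\,h^2}{\log(2N/r)}\Big\}.\tag{3.2}$$

*Proof.* We take $\varepsilon=\frac12$. By increasing $C$ we may assume that $h$ is large. We may also assume that $r$ is large: for bounded $r$, use a union bound over $B(z,r)$ and the estimate $G_V(x,x)\le C\log(2N)$.

A $*$-path as in (3.2) crosses one of four rectangles of size $2r\times6r$ in the short direction. After a lattice isometry, it suffices to bound the probability of the event $F$ that a high $*$-path crosses $[-r,r]\times[-3r,3r]$ from left to right. This event is empty unless the rectangle meets $V$, and in that case $V\subset B(0,5N)$. By (1.4) we may take $V=B(0,5N)$.

We explore from $\Sigma=\mathbb Z\times\{4r\}$ in $\Lambda=[-r,r]\times[-5r,5r]$. On $F$, every path in $\Lambda$ from $\Sigma$ to a site below height $-3r$ passes through a high site on the way. So $A$ has no site below height $-3r$. Consequently the depth takes every integer value in $[0,r]$ on the segment $I=\{0\}\times[-4r,4r]$.

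Let $\rho$ be the dyadic number in $(r/64,r/32]$, and choose $n$ with $L_n\le\sqrt r<L_{n+1}$. As $r$ is large, $L_n<\rho/K$ and $R_n\le r/2$. On $F$, pick $x\in I$ with $\delta(x)=\rho/K$. Since $12\rho\le r/2$, the two parts of Lemma 2.4 show that one of the following holds:

a) there is an $n$-defect within distance $r/2$ of $I$;

b) $\mathcal C_n(z',4\rho)$ occurs for some $z'\in\rho\mathbb Z^2$ within distance $2\rho$ of $I$;

c) some $x\in I$ has $\delta(x)=\rho/K$ and $|H(x)|\ge h/4$.

We have $L_n\ge r^{5/14}$. By Lemma 2.1 and (3.1), event a) has probability at most $Cr^{2-5\kappa/14}\le Ce^{-ch^2}$. Event b) involves boundedly many $z'$, so by (2.7) its probability is at most $Ce^{-c_1h^2}$.

For c), apply (1.8) with $s=\rho/(8K)$. On this event, for any $\lambda>0$,
$$\cosh(\lambda h/4)\le Cs^{-2}\sum_{u\in\Lambda}\cosh(\lambda\bar H(u)).$$
By (1.2) and the bound $\mu_s\le Cs^{-2}$, the variance of $\bar\varphi(u)$ is at most $C\log(2N/r)$. Since $\bar H(u)$ is a conditional expectation of $\bar\varphi(u)$, the right-hand side has mean at most $C\exp\{C\lambda^2\log(2N/r)\}$. Markov's inequality with $\lambda=ch/\log(2N/r)$ bounds the probability of c) by the right-hand side of (3.2). $\square$

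**Corollary 3.3.** *Let $0<\eta\le1$, $N\ge6/\eta$ and $V\subset B(0,N)$. Outside an event of $\mathbb P_V$-probability at most*
$$C\eta^{-2}\exp\{-ch^2/\log(2/\eta)\},\tag{3.3}$$
*all high $*$-paths have diameter at most $\eta N$, and every rectangle with both sides longer than $\eta N$ is crossed in both directions by low paths. Moreover (0.4) holds.*

*Proof.* Cover $B(0,N)$ by at most $C\eta^{-2}$ balls of radius $r=\lfloor\eta N/6\rfloor$ and apply (3.2) to each. This gives the bound on diameters. The statement on rectangles, and with it the upper bound in (0.4), follows by duality.

For the lower bound, take $V=B(0,2N)$. Let $E$ be the event that a path on which $|\varphi|\le h'$ crosses $B(0,N)$ from top to bottom. By what precedes, $\mathbb P_V[E]\ge\frac12$ for some absolute constant $h'$. Choose $f$ supported in $V$, equal to $h+h'+1$ on $B(0,N)$, with $\|\nabla f\|^2\le C(1+h^2)$. The Cameron–Martin formula and the Cauchy–Schwarz inequality give
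$$\mathbb P_V[\varphi-f\in E]\ge\mathbb P_V[E]^2\,e^{-\|\nabla f\|^2}\ge c\,e^{-Ch^2}.$$
On this event a high path blocks all low left-right crossings. $\square$

We finish with the phase transition and the exponent.

**Theorem 3.4.** *One has $\frac15\le h_c<\infty$. Both $h^2\underline\xi(h)$ and $h^2\overline\xi(h)$ tend to $\pi/16$ as $h\to\infty$.*

*Proof.* Given the other values, $\varphi_x$ is Gaussian with variance $\frac14$, so $x\in V$ is low with conditional probability at most $1.6\,h$. Counting self-avoiding paths gives $\theta_N(h)\le C(4.8\,h)^N$, whence $h_c\ge\frac15$. The finiteness of $h_c$ will follow from the next step.

*Upper bound on $\overline\xi$.* Fix $\varepsilon\in(0,\frac12]$ and $h\ge C(\varepsilon)$, and write $h'=(1-\varepsilon)h$. Take $V=B(0,2N)$ and explore from $\Sigma=V^c$ in $\Lambda=\mathbb Z^2$. We first show that
$$\mathbb P_V[\delta(0)\ge r,\ |H(0)|<h']\le r^{-c(\varepsilon)h^2}\quad\text{for }r\ge C(\varepsilon).\tag{3.4}$$

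Let $\rho\ge r/2$ be dyadic, and choose $n$ with $L_n<\rho\le L_{n+1}$. Suppose that $\rho\le\delta(0)<2\rho$, that $|H(0)|<h'$, and that $B(0,2\rho^3)$ contains no $n$-defect. Then $B(0,\rho^2)$ contains an $n$-zero. Indeed, otherwise Lemma 2.3, (1.7) and (2.4) would give
$$|H(0)|\ge h_n\big(1-c_0(2/\rho)^\alpha\big)\ge h'.$$
By Lemma 2.2 in $B(0,\rho^3)$, the event $\mathcal C_n(0,t)$ then occurs for every dyadic $t\in[\rho^2,\rho^3]$. Using (3.1), (2.2) and (2.7), we get
$$\mathbb P_V[\rho\le\delta(0)<2\rho,\ |H(0)|<h']\le C\rho^{6-5\kappa/7}+\rho^{-c_1h^2}.$$
Summing over $\rho$ proves (3.4).

Now carry out the exploration one site at a time, through sets $V^c=A_0\subset A_1\subset\cdots$. At each step we reveal the first site, in a fixed order, that is unrevealed and has a revealed low neighbor. The successive conditional means of $\varphi_0$ form a martingale running from $0$ to $H(0)$. Given the past, its next increment is centered Gaussian with variance
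$$G_{V\setminus A_j}(0,0)-G_{V\setminus A_{j+1}}(0,0).$$
These variances add up to at most $G_V(0,0)$.

Interpolate the increments by independent Brownian bridges, and continue after the last one with an independent Brownian motion. This produces a standard Brownian motion $W$ such that $H(0)=W_\tau$ for a random time $\tau\le G_V(0,0)$. Optional stopping for the martingale $\cos(\pi W_t/2h')\,e^{\pi^2t/8h'^2}$ shows that $W$ stays in $(-h',h')$ up to time $t$ with probability at least $e^{-\pi^2t/8h'^2}$. With (1.2) we obtain
$$\mathbb P_V[|H(0)|<h']\ge c\,N^{-\pi/(16h'^2)}.\tag{3.5}$$

Take $r=\lceil N^{\varepsilon/h^2}\rceil$. The right-hand side of (3.4) is then at most $N^{-\varepsilon c(\varepsilon)}$. For $h\ge C(\varepsilon)$ this is negligible against (3.5) as $N\to\infty$. Hence, for large $N$,
$$\mathbb P_V[\delta(0)<r]\ge c\,N^{-\pi/(16h'^2)}.$$
When $\delta(0)<r$, some $y\in B(0,r)$ is joined to $V^c$, and so to $S(y,N)$, by a low path. Since $B(y,N)\subset V$, (1.4) bounds the probability of this by $\theta_N(h)$ for each $y$. Thus $\theta_N(h)\ge c\,r^{-2}N^{-\pi/(16h'^2)}$, and
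$$h^2\,\overline\xi(h)\le\frac{\pi}{16(1-\varepsilon)^2}+2\varepsilon\quad\text{for }h\ge C(\varepsilon).\tag{3.6}$$

*Lower bound on $\underline\xi$.* Fix $t\ge1$, and let $\beta$ be a Brownian bridge of duration $t$ from $0$ to $0$. The eigenfunction expansion on $(-1,1)$ gives
$$p_t:=P[\sup|\beta|\le1]=\sqrt{2\pi t}\sum_{j\ge1\text{ odd}}e^{-j^2\pi^2t/8}\le C\sqrt t\,e^{-\pi^2t/8}.$$
Choose an integer $J\ge2$ and $\varepsilon>0$ such that
$$P\Big[\max_{0<k<J}|\beta(kt/J)|\le1+2\varepsilon\Big]\le2p_t.\tag{3.7}$$
Let $M$ be the largest multiple of $J$ with $M\log2\le2\pi th^2$. For dyadic $R$, put $V_R=\{R<|x|<2^MR\}$. We claim that for large $h$, uniformly in $R$,
$$\mathbb P_{V_R}[\text{a low path joins }S(0,R)\text{ to }S(0,2^MR)]\le3p_t.\tag{3.8}$$

For $0<k<J$, let $r_k=2^{kM/J}R$, $x_k=(r_k,0)$ and $U_k=\{r_k/4<|x|<12r_k\}$. For large $h$ the $U_k$ are disjoint, non-adjacent subsets of $V_R$. Write $\varphi=\psi_k+\Phi_k$, where $\Phi_k$ is the conditional mean of $\varphi$ given its values off $U_k$. Then $\Phi_k$ is harmonic on $U_k$, and $\psi_k$ has law $\mathbb P_{U_k}$. Set $Y_k=\Phi_k(x_k)$.

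By Theorem 3.2 and duality, the annulus $\{r_k\le|x|\le3r_k\}$ contains a circuit around the origin on which $|\psi_k|\le\varepsilon h$, except with probability $Ce^{-c\varepsilon^2h^2}$. The oscillation of $\Phi_k$ on this annulus has mean at most $C$. This follows from (1.9) and (1.10) with $s=r_k/8$ and $\Psi=|\cdot|$, because $\mathbb E|\langle\vartheta,\nabla\Phi_k\rangle|\le\|\vartheta\|$.

A path as in (3.8) meets each of these circuits. So, outside an event whose probability tends to zero as $h\to\infty$, uniformly in $R$, its existence forces
$$|Y_k|\le(1+2\varepsilon)h\quad\text{for }0<k<J.\tag{3.9}$$

The Markov property gives $\operatorname{Cov}(Y_k,Y_l)=G_{V_R}(x_k,x_l)$ for $k<l$, and $\operatorname{Var}Y_k=G_{V_R}(x_k,x_k)-G_{U_k}(x_k,x_k)$. By optional stopping for $a(X)$, the walk from $x_k$ leaves $V_R$ through the outer boundary with probability $k/J+O(1/M)$. Inserting this into (1.2) yields
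$$\operatorname{Cov}(Y_k,Y_l)=\frac{M\log2}{2\pi}\,\frac kJ\Big(1-\frac lJ\Big)+O(1)\quad\text{for }k\le l,$$
uniformly in $R$. Hence the Gaussian vector $(Y_k/h)_k$ converges in law to $(\beta(kt/J))_k$ as $h\to\infty$, uniformly in $R$. Together with (3.7) and (3.9), this proves (3.8).

Finally, $B(0,N)$ contains the annuli $V_{2^{iM}}$ for $0\le i<\lfloor(\log_2N)/M\rfloor$. They are pairwise non-adjacent, so the free field on their union consists of independent fields. By (1.4) and (3.8),
$$\theta_N(h)\le(3p_t)^{\lfloor(\log_2N)/M\rfloor}.$$
When $t$ is large enough that $3p_t<1$, it follows that
$$\liminf_{h\to\infty}h^2\,\underline\xi(h)\ge\frac{\pi^2t/8-\log(C\sqrt t)}{2\pi t}.$$
Letting $t\to\infty$ here and $\varepsilon\to0$ in (3.6) completes the proof. $\square$

**Remark 3.5.**

1) By [10], Corollary 3.3 says that the occupation field of the loop soup of intensity $1/2$ has macroscopic crossings below a bounded level. By monotonicity the same holds for all smaller intensities, the case treated in [6]. The crossings in [6] are also shown to lie in the carpet of the loop soup, and we make no such claim.

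2) Our argument does not locate $h_c$, and does not show exponential decay for every $h<h_c$. It also leaves open the nature of the transition, for which [7] predicts Berezinskii–Kosterlitz–Thouless behavior. In view of (0.5), it is natural to expect that for large $h$ the low cluster of the boundary converges to a two-valued set whose parameter is asymptotic to $h$. We have not proved this. $\square$
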